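\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb E}\def\P{\mathbb P}\def\N{\mathbb N}
\def\cK{\mathcal K}\def\cU{\mathcal U}\def\cD{\mathcal D}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cG{\mathcal G}\def\cV{\mathcal V}
\def\p{\mathbf p}\def\eps{\epsilon}\def\bX{\bar X}\def\by{\bar y}
\def\sa{\mathsf a}\def\sfb{\mathsf b}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.} }

\begin{document}
\title{A copolymer near a selective interface:\\ smoothness of the quenched critical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a directed copolymer with i.i.d.\ charges near a selective interface. The excursion
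lengths have tail exponent $1<\alpha<2$, which covers simple random walk. Bolthausen, den
Hollander and Opoku identified the quenched critical curve as the zero set of a variational
formula, and placed it strictly between two explicit curves. No closed expression for it is
known, and the regularity provided by convexity would allow a dense set of corners. For every
charge distribution with finite exponential moments we prove:
\begin{itemize}
\item[(1)] The quenched critical curve is infinitely differentiable at every positive interaction strength.
\item[(2)] The value of the variational formula is infinitely differentiable between the two explicit curves.
\item[(3)] The quenched critical curve of the disordered pinning model is infinitely
differentiable wherever it differs from the annealed one.
\end{itemize}
The proof is a renormalization argument. It shows that, on large scales, any two critical
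systems agree after a change of the unit of length, up to an error smaller than any prescribed
negative power of the logarithm of the length.

\medskip\noindent{\it AMS subject classifications.} 60K37, 82B27, 82B28, 82B44.
\end{abstract}

\section{Introduction and main results}

Sections~\ref{S1.1} and \ref{S1.2} introduce the models and their critical curves. The results
are stated in Section~\ref{S1.3} and compared with the literature in Section~\ref{S1.4}.
General references are \cite{Gi07,dH09}.

\subsection{The copolymer and the pinning model}\label{S1.1}

The charges $\omega=(\omega_i)_{i\in\N}$ are i.i.d.\ with law $\P$, mean $0$ and variance $1$,
and $\Lambda(t)=\log\E e^{-t\omega_1}$ is finite for all real $t$. The excursion length
distribution $\rho$ is strictly positive on $\N$ and satisfies
\begin{equation}\label{rho}
\rho(m)=2c_0\,m^{-\alpha}\,[1+O(m^{-\delta_0})],\qquad 1<\alpha<2,\quad c_0,\delta_0>0.
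\end{equation}
For integers $x<y$ let
\begin{equation}
Z(x,y)=\sum_{j\ge1}\ \sum_{x=t_0<\dots<t_j=y}\ \prod_{i=1}^jK(t_{i-1},t_i)\,\zeta_{t_i},
\qquad Z(x,x)=1 .
\end{equation}
The \emph{copolymer}, with parameters $\p=(\beta,h)$ and $a$, corresponds to
\begin{equation}\label{K}
K(x,y)=\tfrac12\rho(y-x)\big(1+e^{H(x,y)}\big),\qquad
H(x,y)=-2\beta\sum_{x<i\le y}(\omega_i+h),\qquad \zeta_y=e^a .
\end{equation}
The two terms in $K$ describe an upper and a lower excursion. The usual model has $a=0$, and $a$
is an auxiliary reward per return to the interface. The \emph{pinning model}, with parameters
$\p=\beta$ and $a$, corresponds to $K(x,y)=\rho(y-x)$ and $\zeta_y=e^{a+\beta\omega_y}$.

\medskip\noindent{\bf Example.} Simple random walk returns to zero at even times only. Grouping
the monomers in pairs gives a model of the above form with $\alpha=\frac32$ and $\delta_0=1$, in
which $\beta$ and $h$ are multiplied by $\sqrt2$ for the copolymer.

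\subsection{Quenched free energy and critical curve}\label{S1.2}

The quenched free energy $g(\p,a)=\lim_n\frac1n\log Z(0,n)\ge0$ exists a.s.\ and in $L^1$. It is
convex in $(\beta,\beta h,a)$ and non-decreasing in $a$. Hence
\[
a_c(\p)=\sup\{a\colon g(\p,a)=0\}
\]
is concave in $(\beta,\beta h)$, and continuous on any open set on which it is finite. For the
pinning model $a_c$ is the quenched critical curve, and the annealed curve is $-\Lambda(-\beta)$.
For the copolymer the two curves are
\[
h_c^{\rm que}(\beta)=\inf\{h\colon g(\beta,h,0)=0\},\qquad h_c^{\rm ann}(\beta)=\Lambda(2\beta)/2\beta .
\]

Bolthausen, den Hollander and Opoku \cite{BdHO} introduced the variational formula
\[
S(\beta,h)=S^{\rm que}(\beta,h;0)=\sup_Q\,[\Phi_{\beta,h}(Q)-I^{\rm que}(Q)],
\]
an energy minus a quenched large deviation rate, maximized over stationary laws of sequences of
words. We use three of their results.
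\begin{itemize}
\item[(F1)] Let $W_N(t)$ be the contribution of the paths with $N$ excursions to
$\sum_ne^{-tn}Z(0,n)$ at $a=0$. Then $S=\lim_{t\downarrow0}\limsup_N\frac1N\log W_N(t)$.
\item[(F2)] $S(\beta,h)$ is finite for $h>h_c^{\rm ann}(\beta/\alpha)$.
\item[(F3)] $h_c^{\rm que}(\beta)$ is the only zero of the convex non-increasing function
$S(\beta,\cdot)$, and $h_c^{\rm ann}(\beta/\alpha)<h_c^{\rm que}(\beta)<h_c^{\rm ann}(\beta)$ for all $\beta>0$.
\end{itemize}
For general $a$ we have $\sum_{n\geq1}e^{-tn}Z(0,n)=\sum_Ne^{aN}W_N(t)$, so (F1) says that $a_c=-S$.

\subsection{Main results}\label{S1.3}

Define the open set
\[
\cU=\begin{cases}
\{(\beta,h)\colon\beta>0,\ h_c^{\rm ann}(\beta/\alpha)<h<h_c^{\rm ann}(\beta)\}&\text{(copolymer)},\\
\{\beta>0\colon a_c(\beta)>-\Lambda(-\beta)\}&\text{(pinning model)}.
\end{cases}
\]

\begin{theorem}\label{main}
In both models, $a_c$ is infinitely differentiable on $\cU$. In particular, so is the
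variational formula $S$.
\end{theorem}

The first two corollaries concern the critical curves.

\begin{corollary}\label{cop}
The function $\beta\mapsto h_c^{\rm que}(\beta)$ is infinitely differentiable on $(0,\infty)$.
\end{corollary}

\begin{corollary}\label{pin}
If $\frac32\le\alpha<2$, then the quenched critical curve of the pinning model is infinitely
differentiable on $(0,\infty)$.
\end{corollary}

The third concerns the copolymer path close to the transition. Let $R_n(\beta,h)$ be the mean
number of monomers below the interface divided by the mean number of excursions. Both means are
taken under the Gibbs measure associated with $Z(0,n)$ at $a=0$, and then under $\P$.

\begin{corollary}\label{ratio}
As $h\uparrow h_c^{\rm que}(\beta)$, both $\liminf_nR_n(\beta,h)$ and $\limsup_nR_n(\beta,h)$
converge to
\[
-(2\beta)^{-1}\,\partial_hS(\beta,h_c^{\rm que}(\beta))\in(0,\infty).
\]
\end{corollary}

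\subsection{Discussion}\label{S1.4}

\step1 Since \cite{BdH97}, work on the critical curve has mostly concerned bounds
\cite{BG04,BGLT08,BdHO} and the slope at $\beta=0$ \cite{CG10,BCPSZ14}. At positive $\beta$,
convexity shows that the curve is locally Lipschitz. To our knowledge, even its
differentiability was open, and the same holds for the pinning model with a shifted critical point.

\step2 The free energy is smooth inside the localized phase \cite{GT06b}. This does not help to
locate the boundary of that phase by the implicit function theorem, because the gradient of the
free energy vanishes there \cite{GT06a}. Finite-volume approximations do not help directly
either. Their error is expected to be of order $(\log n)^{-2}$, and each derivative costs a power
of $\log n$. We get around this by approximating the critical curve with the help of a
\emph{fixed critical system}, observed at a variable length. Proposition~\ref{match} shows that
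this is accurate to all orders in $1/\log n$.

\step3 The coalescence equation \eqref{flow} and its exponential solution are due to Derrida and
Retaux \cite{DR14}, who proposed them as a description of depinning. The equation and the
related recursive model were studied in \cite{CDDS20,HMP20,CDDHLS21}. Its reduction to a linear
second-order equation is known from \cite{CDDS20} and from inverse spectral theory \cite{Si99}.
Here we need to derive the equation, and its linearization in operator norm, from the polymer.
The higher derivatives come from a Huygens principle for the linearization: all but two of its
modes disappear (Lemma~\ref{huy}).

\step4 We also borrow the rare stretch strategy of \cite{BG04} and the fractional moment method
of \cite{DGLT09,BGLT08}. The use of the critical moment exponent in Lemma~\ref{rare}(iii) is
inspired by the work of Junk and Lacoin \cite{JL,La25} on directed polymers. Lindeberg's
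replacement method and invariant cones are used in their standard form.

\step5 We do not prove analyticity, and we do not obtain the value of the slope at $\beta=0$. The
restriction $\alpha<2$ is essential for our proof of Lemma~\ref{aver}. The polynomial error term
in \eqref{rho} is what makes a change of the unit of length an almost exact symmetry.

\subsection{Outline}

Section~\ref{S2} collects estimates for partition functions of blocks. Section~\ref{S3} computes
one renormalization step for the difference of two systems. Section~\ref{S4} finds the
large-scale profile of a critical system, and Section~\ref{S5} matches two critical systems to
all orders. Theorem~\ref{main} and its corollaries are proved in Section~\ref{S6}.

\section{Block partition functions}\label{S2}

\subsection{Notation}

Put $q=1/\alpha\in(\frac12,1)$. In the pinning model we set $e^H\equiv0$ and shift $a$ by
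$\log2$, so that $K$ has the form \eqref{K} in both models. Write $\theta=(\p,a)$, fix a closed
ball $\mathcal P\subset\cU$, and let
\[
\cK=\{(\p,a_c(\p))\colon\p\in\mathcal P\}.
\]
This set is compact. The constants $c,C$ may change from line to line and are uniform on $\cK$.
The definition of $\cU$ has two consequences.
\begin{itemize}
\item[(A1)] There are $s_0\in(q,1)$ and $\gamma>0$ such that $\E e^{sH(0,m)}\le e^{-\gamma m}$ for
all $m$, all $s\in[q,s_0]$ and all $\theta$ near $\cK$.
\item[(A2)] For every $\theta\in\cK$ there is an $n$ with $\E Z(0,n)>1$.
\end{itemize}
To an interval of integers $I=(u,u+n]$ we attach the random measure
\[
\mu_I=c_0n^{-\alpha}\sum_{x\le y\in I}\zeta_xZ(x,y)\,\delta_{((x-u)/n,\,(y-u)/n)},\qquad
\mu_I[v,v']=\int v(x)v'(1-y)\,\mu_I(dx,dy).
\]
Its mass is $X_I=\mu_I[1,1]$. We also need a version with singular weights at the two ends:
\[
\bX_I=\sum_{x\le y\in I}w_I(x)\,\zeta_xZ(x,y)\,w'_I(y),\qquad
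w_I(x)=\frac{1+e^{H(u,x)}}{(x-u)^{\alpha/2}},\quad w_I'(y)=\frac{1+e^{H(y,u+n)}}{(u+n+1-y)^{\alpha/2}} .
\]
These variables depend only on the charges in $I$. For $I=(0,n]$ we use the index $n$. Clearly
$X_n\le C\bX_n$, and $n^\alpha X_n$ is non-decreasing in $n$.

For real $r$ let $\psi_r(t)=(e^{\alpha r}+t)^q-e^r$. This function is concave, increasing and
subadditive, and
\begin{equation}\label{psi}
\psi_r(t)\asymp t^q\min(1,te^{-\alpha r})^{1-q},\qquad
\psi_r(t)\le e^{-\alpha r(s-q)}t^s\quad(q\le s\le1).
\end{equation}
Our basic quantities are
\[
F_n(r)=\E\psi_r(X_n),\qquad y_n=\E X_n^q,\qquad \by_n=\E\bX_n^q,
\]
and the measure $f_n(dx)=\E[X_n^q;\,q\log X_n\in dx]$ on $(0,\infty)$. By \eqref{psi}, $F_n(r)$ is
the tail $f_n((r,\infty))$ smoothed on scale $1$.

\subsection{Rare stretches}

\begin{lemma}\label{rare}
For $\theta\in\cK$:
\begin{itemize}
\item[(i)] $\E Z(0,n)^q\le1$ for all $n$;
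\item[(ii)] $y_n\le C$ and $F_n(r)\le C_0/r$ for all $n$ and all $r>0$;
\item[(iii)] $\liminf_ny_n=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\E Z(0,n_1)^s>1$ for some $n_1$. Apply Cram\'er's theorem to the i.i.d.\ variables
$\log Z((j-1)n_1,jn_1)$ and use supermultiplicativity. This gives $s'<s$ and, for all large $r$,
a length $n(r)=O(r)$ such that
\begin{equation}\label{cramer}
\pi(r):=\P\big(Z(0,n(r))\ge e^r\big)\ge e^{-s'r}.
\end{equation}

\step1 If (i) fails, then \eqref{cramer} holds with $s'<q$. Divide $\N$ into stretches of length
$n(r)$, and let the path visit exactly those on which this event occurs, using upper excursions
in between. By Jensen's inequality the mean gain per visited stretch is at least
$r-\alpha\log(n(r)/\pi(r))-C$. This is positive for large $r$, contradicting $g(\theta)=0$.

\step2 Divide $\N$ into blocks of length $n$, and call a block heavy if its mass is at least $t$.
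Put $\pi=\P(X_n\ge t)$ and $e=\E[X_n^q;X_n\ge t]$. Suppose that the heavy blocks among the first
$M$ are $i_1<\dots<i_m=M$, and put $i_0=0$. Visiting exactly these blocks gives
\[
\sum_{y\le Mn}Z(0,y)\ge\prod_{l=1}^mc\,(i_l-i_{l-1})^{-\alpha}X_{\text{block }i_l}.
\]
Hence the $q$-th moment of the left side dominates the renewal sequence with weights
$c\,e\,(1-\pi)^{d-1}/d$, $d\in\N$. By (i) this moment is at most $Mn$, so the weights have sum at
most $1$. Taking $t=0$ gives $y_n\le C$. For $t=e^{\alpha r}$ we then have $\pi\le Ce^{-r}$, and the
sum is at least $c\,e\,(r-C)$. Thus $f_n((r,\infty))\le C/(1+r)$, and (ii) follows from \eqref{psi}.

\step3 Let $q^*$ be the largest $s$ for which $\E Z(0,n)^s\le1$ for all $n$. By (i) and (A2),
$q\le q^*\le1$. Let $\pi_t=\P(\max_{1\le n\le N}Z(0,n)\ge t)$. Restarting $j$ times at the first
passage above $t$ gives $(\pi_tt^{q^*})^j\le jN$. Letting $j\to\infty$ and then $N\to\infty$, we get
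\begin{equation}\label{tail}
\P\big(\sup_{n\geq1}Z(0,n)\ge t\big)\le t^{-q^*}.
\end{equation}
Fix $\delta>0$, let $N$ be large, and put $r=2\alpha\log N$. By \eqref{cramer} and \eqref{tail},
the events $B_n=\{Z(n,n+n(r))\ge e^r\}$ have a probability $\pi$ with
$e^{-(q^*+\delta)r}\le\pi\le N^{-2}$.

Let $n\le N$ run through one residue class modulo $n(r)$. Consider the event that
$Z(0,n)\ge t$, that $B_n$ occurs, and that no later $B_{n'}$ in the class occurs. These events are
disjoint and have probability at least $\frac12\pi\,\P(Z(0,n)\ge t)$. Each implies
$\sup_{n'}Z(0,n')\ge te^r$. Hence \eqref{tail} yields
\[
\sum_{n\le N}\P(Z(0,n)\ge t)\le2n(r)e^{\delta r}t^{-q^*}\le N^{5\delta}t^{-q^*},\qquad t>0 .
\]
Integrate this over $t\ge N^{-1/s}$, for $s<q^*$. For $U_N=\sum_{n=0}^NZ(0,n)$ we obtain
\[
\E U_N^s\le1+\sum_{n=1}^N\E Z(0,n)^s\le C_sN^{5\delta+(q^*-s)/s},
\]
and the exponent can be made arbitrarily small. On the other hand,
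$U_{2N}\ge U_N(1+cX_{(N,2N]})$, where the two factors are independent. Therefore
$\liminf_j\E(1+cX_{2^j})^{q/2}=1$, and $X_n\to0$ in probability along a subsequence. By (ii) the
variables $X_n^q$ are uniformly integrable, which gives (iii).
\end{proof}

\subsection{Chains of cells}

Divide $(0,N]$ into $M\ge2$ cells $I_1,\dots,I_M$ whose lengths differ by at most a factor $2$.
For $i<j$, $y\in I_i$ and $x\in I_j$ we have
\begin{equation}\label{jump}
K(y,x)\le C(j-i)^{-\alpha}\,w'_{I_i}(y)\,\phi_{ij}\,w_{I_j}(x).
\end{equation}
Here $\phi_{ij}=1+e^H$, with $H$ evaluated on the cells strictly between $I_i$ and $I_j$. Classify
the paths by the chain of cells that they visit. With $i_0=0$ and $i_{m+1}=M+1$, this gives
\begin{equation}\label{chain}
\bX_N\le\sum_{m\ge1}C^m\!\!\sum_{i_1<\dots<i_m}\!\!i_1^{-\alpha/2}(M+1-i_m)^{-\alpha/2}
\prod_{l=1}^{m-1}(i_{l+1}-i_l)^{-\alpha}\prod_{l=1}^m\bX_{I_{i_l}}\prod_{l=0}^m\phi_{i_li_{l+1}} .
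\end{equation}
The same bound holds for $X_N$, with $M^{-\alpha}$ in place of the first two factors. The random
factors in each term are independent, and $\E\phi_{ij}^s\le2$ for $s\in[q,s_0]$.

\begin{lemma}\label{chains}
There is a $c_1>0$ with the following property, for $\theta$ near $\cK$ and $s\in[q,s_0]$. Suppose
that $\E\bX_{I_i}^s\le z$ for all $i$ and that $z\log M\le c_1$. Then
\[
\E\bX_N^s\le CM^{-(\alpha s-1)/2}z .
\]
Moreover, the $s$-th moment of the contribution to $X_N$ is at most $Cz^2\log M$ for the paths
that visit two or more cells, at most $Cz/M$ for the paths that visit a given cell, and at most
$Ce^{-\gamma N/2M}$ for the paths with a lower excursion that covers a cell.
\end{lemma}

\begin{proof}
Apply $(\sum t_i)^s\le\sum t_i^s$ to \eqref{chain}. For $s=q$, each interior gap contributes
$\sum_{d\le M}d^{-1}\le C\log M$. The position of the chain contributes a bounded factor, because
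$\sum_ii^{-1/2}(M'+1-i)^{-1/2}\le\pi$ for every $M'$. So the terms of order $m$ add up to at most
$Cz(Cz\log M)^{m-1}$. For $s>q$, one of the $m+1$ gaps is at least $M/(m+1)$, which yields the
additional power of $M$. The other bounds are partial sums of the series for $X_N$. In the last
one, some factor $\phi$ is replaced by $e^H$, and (A1) applies.
\end{proof}

\begin{lemma}\label{aver}
For $\theta\in\cK$ and large $n,N$:
\begin{itemize}
\item[(i)] $\by_N\le Cy_N+e^{-N^c}$, and $\E\psi_r(\bX_N)\le C/r+e^{-N^c}$ for $r>0$.
\item[(ii)] If $\by_n\le z$, $b=\log(N/n)>0$ and $z(1+b)\le c$, then
\[
\by_N\le Cz+e^{-N^c},\qquad \by_N\le C\big[F_n(b/2)+z^2(1+b)+e^{-cb}\big].
\]
\item[(iii)] $\E\bX_n^s\ge c\,(s-q)$ for all $s\in(q,s_0]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $u$ uniformly in $(0,N/3]$ and, independently, $m$ uniformly in $[N/3,2N/3]$. We
average $\bX_{(u,u+m]}$ over $u$ and $m$. Each pair of end points has probability at most
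$CN^{-2}$.

At the left end, the first term of $w$ gives $\sum_u(x-u)^{-\alpha/2}\le CN^{1-\alpha/2}$, since
$\alpha<2$. For $x-u\le N^{(2-\alpha)/\alpha}$, the second term is at most
$CN^{1-\alpha/2}K(u,x)$, so it can be absorbed by letting the path start at $u$. (This term is
present only for the copolymer, where $\zeta$ is constant.) The right end is treated in the same
way. The remaining terms have $q$-th moment at most $e^{-N^c}$, by (A1) and
Lemma~\ref{rare}(i). Apart from them, the average is at most $CX_N$.

By concavity, the average over $m$ of $\E\psi(\bX_m)$ is therefore at most
$C\,\E\psi(X_N)+e^{-N^c}$, both for $\psi=\psi_{r/2}$ and for $\psi(t)=t^q$. By Markov's
inequality there is an $m$ such that these bounds hold, with larger constants, for both $m$ and
$N-m$. Now use \eqref{chain} with these two cells, the inequality
$\psi_r(tt')\le C[\psi_{r/2}(t)t'^q+t^q\psi_{r/2}(t')]$, and Lemma~\ref{rare}(ii).

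(ii) Let $M=\lceil N/n\rceil$. By (i) and monotonicity, $\by_N\le Cy_{Mn}+e^{-N^c}$. The first
bound follows from Lemma~\ref{chains}. The paths that visit a single cell contribute
$M^{-\alpha}\sum_iX_{I_i}$ to $X_{Mn}$. Use subadditivity for the terms with
$X_{I_i}>e^{\alpha b/2}$ and Jensen's inequality for the others. The $q$-th moment is then at most
\[
CF_n(b/2)+\big(M^{1-\alpha}e^{(\alpha-1)b/2}y_n\big)^q .
\]
The other paths are covered by Lemma~\ref{chains}.

(iii) Suppose that $z=\E\bX_n^s<c(s-q)$. This remains true after a small increase of $a$. Take
$\log M\asymp1/(s-q)$ so large that $CM^{-(\alpha s-1)/2}\le1$. If $c$ is small, then
Lemma~\ref{chains} can be iterated, and $\E\bX^s_{M^jn}$ stays bounded in $j$. Since
$\zeta_1Z(1,N)\le\bX_N$, the free energy vanishes at the larger value of $a$. This contradicts the
definition of $a_c$.
\end{proof}

\section{One renormalization step}\label{S3}

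\subsection{Statement}

Fix $J\ge2$, $C_1\ge1$ and $\lambda\in[0,1]$. For large $\ell$ put
\[
s=q(1+\lambda/\ell),\qquad L=\log^2\ell,\qquad\eta=1/\lceil e^L\rceil .
\]
A \emph{system} is a pair $(\theta,n)\in\cK\times\N$. We call it \emph{$\ell$-regular} if
$\log n\ge\ell/C_1$ and
\[
\E(\bX_{n'}^q+\bX_{n'}^s)\le C_1/\ell\qquad\text{for }\eta n/2\le n'\le n .
\]
Consider two $\ell$-regular systems $(\theta,n)$ and $(\tilde\theta,\tilde n)$. Denote their
measures by $\mu,f$ and $\tilde\mu,\tilde f$. We also allow the second system to be \emph{empty},
meaning that $\tilde\mu=0$. Define
\[
\cD(v,v',\tau)=\E(\tau+\mu[v,v'])^q-\E(\tau+\tilde\mu[v,v'])^q,\qquad
u(r)=\cD(1,1,e^{\alpha r})=F^\theta_n(r)-F^{\tilde\theta}_{\tilde n}(r).
\]
Note the homogeneity
\begin{equation}\label{hom}
\cD(\sigma v,\sigma'v',\sigma\sigma'\tau)=(\sigma\sigma')^q\,\cD(v,v',\tau).
\end{equation}
Let $\cV_\ell$ be the set of functions $[0,1]\to[\eta^3,1]$ with Lipschitz constant at most
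$\eta^{-3}$. Put
\[
\|u\|_\ell=\ell\sup_{r\ge0}e^{\lambda r/\ell}|u(r)|,\qquad
\|\cD\|_\ell=\ell^{-J}+\ell\sup_{v,v'\in\cV_\ell,\ r\ge-5L}e^{\lambda r/\ell}|\cD(v,v',e^{\alpha r})| .
\]
By \eqref{psi}, $\|u\|_\ell\le\|\cD\|_\ell\le C$. We abbreviate
$\cN_r=\ell^{-1}e^{-\lambda r/\ell}\|\cD\|_\ell$.

\begin{proposition}\label{step}
There are $\eps_0$ and $C$, depending on $C_1$ but not on $J$, such that the following holds for
$\eps\le\eps_0$ and $\ell\ge\ell_0(J,\eps,C_1)$. Let $M\in\N$ satisfy $L^2\le b:=\log M\le\eps\ell$,
and let $\cD^+,u^+$ belong to the systems $(\theta,Mn)$ and $(\tilde\theta,M\tilde n)$.
\begin{itemize}
\item[(i)] For $\ell\le\ell'\le2\ell$,
\[
\|\cD^+\|_{\ell'}\le C\|u\|_\ell+C\eps\|\cD\|_\ell+\ell'^{-J}.
\]
\item[(ii)] For $r\ge0$, up to an error of at most $C\eps^2\cN_r$,
\begin{equation}\label{onestep}
u^+(r)=u(r+b)+\int(f+\tilde f)(dx)\int_0^{b\wedge x}u\big((r+b-x)_++\sigma\big)\,d\sigma .
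\end{equation}
\end{itemize}
\end{proposition}

It is essential that the errors are proportional to the difference between the two systems. For
this we need to know that $\cD$ is continuous relative to its own size.

\begin{lemma}\label{cont}
Let $r\ge0$ and $\ell^{-1}\le\kappa\le\frac18$. Suppose that $v,v'$ have Lipschitz constant at most
$\eta^{-2}$, and that $|v-1|$, $|v'-1|$ and $|\tau e^{-\alpha r}-1|$ are at most $\kappa$. Then
\[
|\cD(v,v',\tau)-u(r)|\le C_JL\kappa\,\cN_r .
\]
\end{lemma}

\begin{proof}
Let $G(t)$ be the value of $\cD$ at
$(1,1,e^{\alpha r})+\frac t{8\kappa}(v-1,v'-1,\tau-e^{\alpha r})$. By \eqref{hom},
$|G|\le C\cN_r$ on $[-1,1]$. For complex $|t|\le2$, the three arguments stay within relative
distance $\frac14$ of their values at $t=0$. Hence $G$ is analytic there, and
$|G|\le C\ell^{-1}e^{-\lambda r/\ell}$ by \eqref{psi}. So a Taylor polynomial of degree
$O(J\log\ell)$ approximates $G$ and $G'$ on $[-1,1]$ to within $\cN_r$. Markov's inequality for
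the derivative of a polynomial gives $|G'|\le C_JL\cN_r$ on $[-1,1]$. Integrate from $0$ to
$8\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{step}}

Fix $v,v'\in\cV_{\ell'}$ and $r\ge-5\log^2\ell'$. Write $\cN=\cN_r$, $\tau=M^\alpha e^{\alpha r}$ and
$\kappa=\ell^{-1/2}$. Since $\|\cD\|_\ell\ge\ell^{-J}$, errors of size $C\ell\eta e^{-\lambda r/\ell}$
are $o(\cN)$.

\step1 \emph{Trimming.} Divide $(0,Mn]$ into $M$ blocks of length $n$. Divide each block into
$1/\eta$ cells of equal length, except that the last cell may be up to twice as long. Discard the
paths that visit the first or last cell of a block, and those with a lower excursion that covers
a cell. Let $\mu_j^\circ$ be what remains of the measure of block $j$, and let $X_j^\circ$ be its mass.

Every remaining jump between blocks is an upper excursion of length at least $\eta n$. We replace
its weight $\frac12\rho(m)$ by $c_0m^{-\alpha}$. We also replace $v,v'$ by constants $v_j,v_j'$ on
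each block. These replacements change the weight of a path by a factor $1+O(\eta^2)$, because
$e^{L^2}\le M\le n^{C_1\eps}$. They turn $\mu_{Mn}[v,v']$ into $M^{-\alpha}T$, where
\[
T=\sum_{m\ge1}\sum_{j_1<\dots<j_m}v_{j_1}v'_{j_m}\int\prod_{l=1}^m\mu^\circ_{j_l}(dx_l,dy_l)
\prod_{l=1}^{m-1}(j_{l+1}-j_l+x_{l+1}-y_l)^{-\alpha}.
\]
By Lemma~\ref{chains},
\begin{equation}\label{trim}
\E\big|\mu_{Mn}[v,v']-M^{-\alpha}T\big|^s\le C\eta,\qquad\E(X_j-X_j^\circ)^s\le C\eta .
\end{equation}
We do the same for the second system. The point is that $T$ is the \emph{same} function of the
rescaled blocks in both systems.

\step2 \emph{Replacing one block at a time.} Fix $i$. Take the blocks to the left of $i$ from the
first system, and those to the right from the second. Then
\[
T=B+\mu_i^\circ[v_i+\xi,\,v_i'+\xi'].
\]
Here $B$ collects the terms that avoid block $i$. The function $\xi(x)$ is the total weight
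arriving from the left at the point $x$ of block $i$, and $\xi'$ is its analogue on the right.
None of these depends on block $i$. Telescoping and using \eqref{psi} and \eqref{trim}, we get
\begin{equation}\label{tele}
\cD^+(v,v',e^{\alpha r})=\frac1M\sum_{i=1}^M\E\,\cG_i+o(\cN),\qquad
\cG_i=\cD(v_i+\xi,\,v_i'+\xi',\,\tau+B).
\end{equation}
Passing from $\mu_i^\circ$ back to $\mu_i$ costs $C\eta e^{-\lambda r/\ell}\,\E\Theta$, with $\Theta$
as in \eqref{Gbound} below. Step 3 shows that $\E\Theta$ is bounded.

The function $\xi$ is a positive combination of functions $(x+t)^{-\alpha}$ with $t\ge\eta/2$.
Hence $v_i+\xi$, divided by its maximum $v_i+\xi(0)$, belongs to $\cV_\ell$. The same holds on the
right. Compare a passage through block $i$ with the jump over it. This gives
\[
\xi(0)\xi'(0)\le C\eta^{-2\alpha}B,\qquad v_i\xi'(0)+v_i'\xi(0)\le C\eta^{-\alpha}B/\min(v\wedge v').
\]
Also $v_iv_i'\le1\le\tau$. Therefore $\tau+B\ge e^{-5\alpha L}(v_i+\xi(0))(v_i'+\xi'(0))$. So
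\eqref{hom} brings the arguments of $\cG_i$ into the range covered by the norm, and
\begin{equation}\label{Gbound}
|\cG_i|\le\cN\,(v_i+\xi(0))^s(v_i'+\xi'(0))^s\le\cN\,\Theta,\qquad\Theta=(1+\xi(0))^s(1+\xi'(0))^s .
\end{equation}

\step3 \emph{The incoming weights.} For a block $j$ define
\[
\Xi_j^\pm=\sum_{m\ge1}\ \sum_{0=d_0<d_1<\dots<d_m}\ \prod_{l=1}^mC_*\,\bX_{(d_l)}\,(d_l-d_{l-1})^{-\alpha}.
\]
Here $\bX_{(d)}$ belongs to the $d$-th cell to the right ($+$) or left ($-$) of block $j$. Only
cells that may be visited are included, and for $j\ne i$ the sum stops at block $i$. If the
constant $C_*$ is large, then \eqref{jump} gives $\xi(0)\le\Xi_i^-$ and $\xi'(0)\le\Xi_i^+$.

As in Lemma~\ref{chains}, $\E(\Xi_j^\pm)^s\le C\eps$. The terms with $m\ge2$ have $s$-th moment at
most $C\eps^2$. The terms with $m=1$ and $d_1\le\eta^{-2}$ have $s$-th moment at most $CL/\ell$.

In probability the sums are much smaller. Group the terms according to $d_1$, and add independent
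dummy cells. This gives $\Xi_j^\pm\le\sum_dW_d\,d^{-\alpha}$, where the $W_d$ are identically
distributed and $\E W_1^q\le C/\ell$. Since
\begin{equation}\label{minsum}
\sum_{d\ge1}\min(1,wd^{-\alpha})\le Cw^q\qquad(w\ge0),
\end{equation}
we obtain
\begin{equation}\label{quiet}
\P(\Xi_j^\pm>\kappa)\le\E\min(1,\Xi_j^\pm/\kappa)\le C\kappa^{-q}/\ell\le C\kappa .
\end{equation}

\step4 \emph{Proof of (i).} Let $Q=\{\Xi_i^-\le\kappa,\ \Xi_i^+\le\kappa\}$. Then
$\E[\Theta;Q^c]\le\E\Theta-\P(Q)\le C\eps$. On $Q$ there are two cases. If
$v_i\wedge v_i'\le\ell^{-1/4}$, then $\cG_i=o(\cN)$ by \eqref{Gbound}. Otherwise \eqref{hom} and
Lemma~\ref{cont} give $\cG_i=(v_iv_i')^qu(r')+o(\cN)$ for some $r'\ge r+b\ge0$. Inserting these
estimates into \eqref{tele} proves (i).

\step5 \emph{One heavy block.} From now on $v=v'=1$ and $r\ge0$, so that $\tau\ge M^\alpha$. We have
\[
B\le CM^\alpha\big(\xi(0)+\xi'(0)+\xi(0)\xi'(0)\big).
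\]
Hence Lemma~\ref{cont} gives $\cG_i=u(r+b)+o(\cN)$ on $Q$.

Call a block $j$ \emph{far} if $d=|i-j|\ge1/\eta$, and put $V_j=X_j^\circ d^{-\alpha}$. Let $Q_j$ be
the event that $V_j\ge1$ and that the four sums $\Xi_i^\pm,\Xi_j^\pm$, with the cells of block $j$
omitted, are at most $\kappa$. The events $Q$ and $Q_j$, $j$ far, are pairwise disjoint. By
\eqref{quiet}, given block $j$, the second condition in $Q_j$ has probability $1-O(\kappa)$.

Suppose that $Q_j$ occurs and that $j<i$; the other case is symmetric. The direct jump from block
$j$ to block $i$ has weight $d^{-\alpha}(1+O(\eta))$. A passage through $m$ intermediate cells
contains a gap of length at least $(d-1)/(m+1)$, measured in blocks. Cut the passage at this gap,
and absorb $(m+1)^\alpha$ into $C_*^m$. The total weight of the indirect passages is then at most
\[
Cd^{-\alpha}(\Xi_j^++\Xi_i^-+\Xi_j^+\Xi_i^-)\le C\kappa d^{-\alpha}.
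\]
The extensions of a path beyond block $j$ that avoid block $i$ have relative weight $O(\kappa)$.
The paths that avoid block $j$ are estimated as on $Q$. Consequently, up to factors $1+O(\kappa)$,
the three arguments of $\cG_i$ equal $1+V_j$, $1$ and $\tau+X_j^\circ$. By \eqref{hom} and
Lemma~\ref{cont}, on $Q_j$,
\begin{equation}\label{Gj}
\cG_i=(1+V_j)^q\,u(r_j)+o(\cN)\,V_j^s,\qquad e^{\alpha r_j}=\frac{\tau+X_j^\circ}{1+V_j}.
\end{equation}

The remaining configurations are negligible. Indeed, $t\mapsto(1+t)^s-1$ is subadditive and is at
most $t^s1_{\{t\ge1\}}+\min(t,1)$. So Step 3 and \eqref{minsum} give
\[
\E\Theta\le1+\sum_{j\text{ far}}\E[V_j^s;V_j\ge1]+C\eps^2+o(1),
\]
where the sum is at most $C\eps$. On the other hand, $\Theta\ge1$ on $Q$ and $\Theta\ge V_j^s$ on
$Q_j$. Hence the expectation of $\Theta$ outside $Q\cup\bigcup_jQ_j$ is at most $C\eps^2+o(1)$.
With \eqref{Gbound} we conclude that
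\begin{equation}\label{almost}
\E\,\cG_i=u(r+b)+\sum_{j\text{ far}}\E\big[(1+V_j)^qu(r_j);\,V_j\ge1\big]+O(\eps^2\cN).
\end{equation}

\step6 \emph{Proof of (ii).} Put $x=q\log X_j^\circ$ and $\sigma=\log d$. The terms with
$\sigma\le x\le\sigma+L$ contribute $O(L\cN/\ell)$ to \eqref{almost}. For $x>\sigma+L$,
\[
(1+V_j)^q=\frac{(X_j^\circ)^q}d\,(1+O(\eta)),\qquad r_j=\sigma+q\log(1+\tau/X_j^\circ)+O(\eta).
\]
By Lemma~\ref{cont}, the sum over $d$ with weights $1/d$ may be replaced by an integral over
$\sigma$, at a cost $o(\cN)$. We have $q\log(1+\tau/X_j^\circ)=(r+b-x)_++O(1)$, and the $O(1)$ is
removed by a shift of $\sigma$. After averaging over $i$, the range of $\sigma$ differs from
$[0,b\wedge x]$ by a set of length $O(L)$. This costs another $O(L\cN/\ell)$.

We have arrived at the sum over the two systems of the expectations of
\[
G(X^\circ)=(X^\circ)^q\int_0^{b\wedge x_+}u\big((r+b-x)_++\sigma\big)\,d\sigma,\qquad x=q\log X^\circ .
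\]
Since $|G'(t)|\le Cb\,\cN t^{s-1}$, \eqref{trim} allows us to replace $X^\circ$ by $X$. This proves
\eqref{onestep}.\qed

\section{The critical profile}\label{S4}

This section proves the following proposition, together with some polynomial bounds that follow
from it. Throughout, $k=\log n$.

\begin{proposition}\label{profile}
There is a $\lambda\in(0,\frac13]$ such that, uniformly on $\cK$, as $n\to\infty$,
\begin{equation}\label{moments}
\E\big(\bX_n^q+\bX_n^{q(1+3\lambda/k)}\big)\le C/k,\qquad
\sup_{z\ge0}e^{2\lambda z}\big|kF_n(kz)-e^{-2z}\big|\to0 .
\end{equation}
\end{proposition}

\subsection{The limiting equation}

A \emph{flow} is a family of measures $f_t$ on $(0,\infty)$, indexed by an interval of times, with
locally bounded masses $y_t$, whose tails $F_t(r)=f_t((r,\infty))$ satisfy $F_t(r)\le C_0/r$ and
\begin{equation}\label{flow}
F_t(r)=F_{t'}(r+t-t')+\int_{t'}^t(f_\sigma*f_\sigma)\big((r+t-\sigma,\infty)\big)\,d\sigma,\qquad t'<t .
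\end{equation}
For densities this reads $\partial_tf=\partial_xf+f*f$. Real indices $t$ refer to a flow, and
indices $n,N$ to the polymer. From \eqref{flow} we get $y_t\le y_{t'}\exp\int_{t'}^ty$. The
transform $\hat f_t(z)=\int e^{zx}f_t(dx)$ satisfies, in integrated form,
\begin{equation}\label{ric}
\partial_t(\hat f-y)=\hat f^2-y^2-z\hat f .
\end{equation}
This follows from \eqref{flow} for $\operatorname{Re}z<0$, and by continuity for
$\operatorname{Re}z=0$.

\begin{lemma}\label{limit}
Let $\ell_j\to\infty$ and $n_j(t)=\lfloor e^{k_j+t\ell_j}\rfloor$. Suppose that the systems
$(\theta_j,n_j(t))$ are $\ell_j$-regular with $\lambda=0$, locally uniformly for $t$ in an open
interval. Then there is a flow such that, along a subsequence,
$\ell_jF_{n_j(t)}(\ell_jr)\to F_t(r)$ for all $t$ and all continuity points $r>0$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{step}(ii) with an empty second system and $b=\eps\ell_j$. By the
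monotonicity of $n^\alpha X_n$, the conclusion extends from multiples of $n$ to all lengths of the
same order. Thus the rescaled functions are non-increasing in $r$, and asymptotically Lipschitz
along the lines $r+t=\text{const}$, uniformly. Helly's theorem gives a convergent subsequence.
By \eqref{psi} and Lemma~\ref{rare}(ii), the rescaled measures $f_{n_j(t)}$ converge to $f_t$
away from $0$, and are tight at infinity.

The inner integral in \eqref{onestep} is Lipschitz in $x$ and vanishes at $x=0$, so we may pass to
the limit:
\[
F_{t+\eps}(r)=F_t(r+\eps)+\int_0^\eps d\sigma\int_{x>\sigma}f_t(dx)\,F_t\big((r+\eps-x)_++\sigma\big)+O(\eps^2).
\]
In particular $F_{t+\sigma}=F_t(\cdot+\sigma)+O(\eps)$ uniformly. So the integral over $x$ equals
$(f_{t+\sigma}*f_{t+\sigma})((r+\eps-\sigma,\infty))+O(\eps)$. Sum over consecutive steps and let
$\eps\downarrow0$ to get \eqref{flow}.
\end{proof}

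\begin{lemma}\label{noburst}
For all $c_*,C'>0$ there is an $I_0$ such that every flow on an interval $[t_1,t_2]$ with
$y_{t_1}\le C'$ and $y_t\ge c_*$ satisfies $I:=\int_{t_1}^{t_2}y\le I_0$.
\end{lemma}

\begin{proof}
For $\xi>0$ let $\Omega_t(\xi)=\frac12\xi-\operatorname{Im}\hat f_t(i\xi)$. By \eqref{ric},
$\partial_t\Omega=2\operatorname{Re}\hat f(i\xi)\,\Omega$. The bound $F_t(r)\le C_0/r$ gives
$y-\operatorname{Re}\hat f(i\xi)\le3C_0\xi$. So $2\operatorname{Re}\hat f(i\xi)\ge y$ for
$\xi\le\xi_0:=c_*/6C_0$. For these $\xi$,
\[
|\Omega_{t_1}(\xi)|\le e^{-I}|\Omega_{t_2}(\xi)|
\le e^{-I}\Big[\tfrac12\xi+\xi\int_0^{1/\xi}\min(C'e^I,C_0/r)\,dr\Big]\le C(1+I)e^{-I}.
\]
Suppose that $I\to\infty$ along a sequence of flows. A weak limit $f$ of the measures $f_{t_1}$ on
$[0,\infty)$ then satisfies $\int\sin(\xi x)f(dx)=\frac12\xi$ for $\xi\le\xi_0$. Integration gives
$\int x^{-1}(1-\cos\xi x)f(dx)=\frac14\xi^2$. Since $4(1-\cos t)-(1-\cos2t)=2(1-\cos t)^2$, we get
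\[
\int x^{-1}(1-\cos\xi x)^2f(dx)=0\qquad\text{for all }\xi\le\xi_0/2 .
\]
So $f$ is concentrated at $0$, which contradicts $\int\sin(\xi x)f(dx)=\frac12\xi$.
\end{proof}

\begin{lemma}\label{rigid}
Suppose that a flow on $(0,\infty)$ satisfies $y_t\ge c/t$ and $\hat f_t(2\lambda/t)\le C/t$ for
some $\lambda>0$. Then $F_t(r)=t^{-1}e^{-2r/t}$.
\end{lemma}

\begin{proof}
Equation \eqref{ric} extends to $\operatorname{Re}z<2\lambda/t$. Expanding at $z=0$, we find for
the moments $m_j=\int x^jf_t(dx)$ that
\[
m_1'=2y(m_1-\tfrac12),\qquad m_3'=2ym_3+6m_2(m_1-\tfrac12).
\]
Since $m_1$ is bounded and $\int^\infty y=\infty$, we have $m_1\equiv\frac12$. Hence $m_3'=2ym_3$.
Moreover $ct^2\le m_1^3/y^2\le m_3\le Ct^2$, so
\begin{equation}\label{inty}
\exp\int_{t_0}^ty\asymp t/t_0,\qquad t_0<t .
\end{equation}
For $|z|\le\lambda/t$ we have $|\hat f_t(z)-y_t|\le C|z|$. Therefore
\[
\Psi_t(z)=\exp\Big[-\int_0^t(\hat f_\sigma(z)-y_\sigma)\,d\sigma\Big],\qquad
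P=z^{-1}\partial_t\Psi,\qquad R=\Psi+P
\]
are well defined and bounded for these $z$. By \eqref{ric} they solve the linear system
\[
\partial_tR=y(R+P),\qquad\partial_tP=-zP+y(R+P).
\]
Solving this system from a small initial time extends $\Psi_t$ to an entire function.

Let $|z|$ be large and put $t_0=\lambda/|z|$. For $\operatorname{Re}z\ge0$ the system gives
$|R|+|P|\le C\exp(2\int_{t_0}^ty)$. For $\operatorname{Re}z\le0$ the same bound on $|\Psi_t|$
follows from its definition, because $|\hat f|\le y$. By \eqref{inty} and Liouville's theorem,
$\Psi_t$ is a polynomial. For real $z<0$ we have $\hat f\ge0$, so
$0<\Psi_t(z)\le C\exp\int_{t_0}^ty\le Ct|z|$. Thus the degree is at most $1$, and $m_1=\frac12$
gives $\Psi_t(z)=1-zt/2$. Hence $\hat f_t(z)-y_t=z/(2-zt)$, which identifies $f_t$.
\end{proof}

\subsection{Proof of Proposition~\ref{profile}}

\step1 We first show that there are $T$ and $\ell_0$ with the following property. If
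$\theta\in\cK$, $\ell_0\le\ell\le\log n$ and $\by_n\le1/\ell$, then there is an
$n'\in(n,ne^{T\ell}]$ such that
\begin{equation}\label{halve}
\by_{n'}\le1/(2\ell),\qquad\by_N\le T/\ell\quad\text{for }n\le N\le n'.
\end{equation}
Fix a large $T$, and suppose that there are counterexamples with $\ell\to\infty$. Let $t_*\le T$
be maximal such that $\by_N\le T/\ell$ for $n\le N<ne^{t_*\ell}$. By Lemma~\ref{aver}(ii),
$\by_N\le C/\ell$ for $N\le ne^{c\ell}$, so $t_*\ge c$. Along a subsequence $t_*$ converges, and
Lemma~\ref{limit} gives a flow on $(0,t_*)$ with $y_t\le C'$ for small $t$.

Since \eqref{halve} fails, $\by_N>1/(2\ell)$ in the whole range. Apply the second bound of
Lemma~\ref{aver}(ii) from time $t$ to time $t+\delta$. In the limit it gives
$\frac12\le C(y_t+T^2\delta)$ for all small $\delta$. So $y_t\ge c_*$, where $c_*$ and $C'$ do not
depend on $T$. Lemma~\ref{noburst} now yields $t_*\le I_0/c_*<T$ and $y_t\le C'e^{I_0}$.

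Apply Lemma~\ref{aver}(ii) once more, starting from time $t_*-\delta$. For times near $t_*$ it
gives $\limsup\ell\by_N\le C(C'e^{I_0}+2T^2\delta)$. This is less than $T$ if $T$ is large and
$\delta$ is small, contradicting the maximality of $t_*$.

\step2 By Lemmas~\ref{rare}(iii) and \ref{aver}(i), each $\theta\in\cK$ has a length $n_0$ with
$\log n_0\ge\ell_0$ and $\by_{n_0}<1/\ell_0$. By continuity and compactness, $n_0$ can be chosen
bounded on $\cK$. Iterate \eqref{halve}, with $n_{j+1}=n'$ and
$\ell_{j+1}=\min(2\ell_j,\log n_{j+1})$. By induction, $\log(n_j/n_0)\le(T+1)\ell_j$. Hence
\begin{equation}\label{1/k}
\by_n\le C_2/k\qquad\text{for all large }n,\text{ uniformly on }\cK .
\end{equation}

\step3 Put $z_n(\delta)=\E\bX_n^{q(1+\delta)}$. We show by induction on $n$ that
$z_n(\lambda'/k)\le4C_2/k$ for some $\lambda'>0$. On any fixed initial range $k\in[k_0,2k_0]$ this
holds for small $\lambda'$, by \eqref{1/k} and continuity.

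For larger $n$, divide $(0,n]$ into cells of length between $n^{1-\eps}$ and $2n^{1-\eps}$, where
$\eps$ is small and depends only on $C_2$ and $c_1$. Put $\delta=\lambda'/((1-\eps)k+1)$. The
induction hypothesis, \eqref{1/k} and Lemma~\ref{chains} give $z_n(\delta)\le C/k$, with $C$
independent of $\lambda'$.

Now split the expectation $z_n(\lambda'/k)$ according to whether $q\log\bX_n$ is below
$k/2\lambda'$, between $k/2\lambda'$ and $Rk/\lambda'$, or above $Rk/\lambda'$. Use \eqref{1/k},
Lemma~\ref{aver}(i) and the bound on $z_n(\delta)$, respectively. We get
\[
k\,z_n(\lambda'/k)\le e^{1/2}C_2+Ce^R(\lambda'+ke^{-n^c})+Ce^{-\eps R/2}.
\]
Choose $R$ large, then $k_0$ large, and then $\lambda'$ small. This closes the induction and
proves the first part of \eqref{moments}, with $\lambda=\lambda'/3$.

\step4 By Lemma~\ref{aver}(iii), $z_n(\lambda/k)\ge c/k$. The Cauchy--Schwarz inequality
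$z_n(\lambda/k)^2\le\by_n\,z_n(2\lambda/k)$ then gives $\by_n\ge c/k$. Lemma~\ref{aver}(ii) with
$b=\eps k$ shows that $F_n(\eps k/2)\ge c/k$ for a fixed small $\eps$.

Take any sequences $\theta_j\in\cK$ and $\ell_j\to\infty$, and apply Lemma~\ref{limit} with
$k_j=0$ on $(0,\infty)$. Every limit satisfies the assumptions of Lemma~\ref{rigid}. Hence
$kF_n(kz)\to e^{-2z}$ for $z>0$, uniformly on $\cK$. One application of \eqref{onestep}, starting
from length $n^{1-\eps}$, gives $kF_n(0)\le1+C\eps+o(1)$. Monotonicity in $z$ and the first part of
\eqref{moments} now give the uniform convergence.\qed

\subsection{Polynomial bounds}

\begin{lemma}\label{poly}
There is a $C_3$ such that the following bounds hold for large $n$ and all $r\ge0$.
\begin{itemize}
\item[(i)] On $\cK$, $|F_{n'}(r)-F_n(r)|\le k^{C_3}(n'-n)/n$ for $n\le n'\le2n$.
\item[(ii)] Within distance $k^{-C_3}$ of $\cK$, the partial derivatives of $F_n(r)$ of order
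$j\ge1$ with respect to $\theta$ are bounded by $C(j)\,k^{C_3j}$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $[0,n]$ into cells whose lengths grow dyadically from $1$ at both ends up to order $n$ in
the middle. For a jump from a cell $I$ to a cell $I'$, \eqref{jump} holds with
$(j-i)^{-\alpha}$ replaced by $(|I||I'|)^{\alpha/2}\Delta^{-\alpha}$. Here $\Delta$ is the largest
length among $I$, $I'$ and the cells in between.

Along a path from $0$ to $n$ these factors telescope. A jump that ends before the middle cell
cancels the factor $|I'|^\alpha$ of its arrival cell. The first jump that reaches or passes the
middle cell gives $Cn^{-\alpha}$. Each later jump cancels the factor of its departure cell. Hence,
on $\cK$,
\[
\E Z(0,n)^q\le\frac Cn\prod_I(1+C\by_{|I|})\le\frac{k^C}n,\qquad
G:=\sum_{m=0}^{2n}\E Z(0,m)^q\le k^C,
\]
by \eqref{1/k}. The paths that end in $(n,n']$ contribute to $X_{n'}$ a term with $q$-th moment
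at most $CG(n'-n)/n$. This gives (i).

For (ii), let $\mathcal E$ be the sum of $1+|\omega_i|$ over the monomers in lower excursions,
plus the same sum over the contact points. For the copolymer, use $1$ instead of $1+|\omega_i|$
at the contact points. Multiply the weight of each path by $e^{\delta\mathcal E}$. By (A1), for
small $\delta$ this increases $K(0,m)\zeta_m$ by an amount with $q$-th moment at most
$C\delta^q/m$. Expanding in these increments, we see that $G$ increases to at most
$G\sum_{i\ge0}(C\delta^qkG)^i\le2G$ when $\delta=k^{-C}$ with $C$ large.

Changing $\theta$ by $c\delta$ multiplies the weights by at most $e^{\delta\mathcal E/2}$. So within
distance $c\delta$ of $\cK$,
\[
\E\big[X_n^q\,\langle e^{\delta\mathcal E/2}\rangle^q\big]\le CG,
\]
where $\langle\cdot\rangle$ is the Gibbs average associated with $X_n$. We have
$|t^i\psi_r^{(i)}(t)|\le C(i)t^q$. By the chain rule and H\"older's inequality, a derivative of
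$\psi_r(X_n)$ of order $j$ is therefore bounded by
\[
C(j)X_n^q\langle\mathcal E^j\rangle\le C(j)\delta^{-j}X_n^q\langle e^{q\delta\mathcal E/2}\rangle
\le C(j)\delta^{-j}X_n^q\langle e^{\delta\mathcal E/2}\rangle^q .
\]
Taking expectations proves (ii).
\end{proof}

\section{Matching two critical systems}\label{S5}

From now on $\lambda$ is as in Proposition~\ref{profile}, and $\tilde\theta\in\cK$ is a fixed
reference point.

\begin{proposition}\label{match}
Let $J\ge2$. For arbitrarily small $\eps>0$ there are a constant $C_J$ and lengths $N_i$, with
$\bar k_i=\log N_i\in[4^i,C_J4^i]$, that have the following property. For all large $i$ and every
$\theta\in\cK$ there is a length $\tilde N$ with $|\log(\tilde N/N_i)|\le\bar k_i^{1/2}$ such that
\[
\sup_{r\ge0}\big|F^\theta_{MN_i}(r)-F^{\tilde\theta}_{M\tilde N}(r)\big|\le C_J\,\bar k_i^{-J/2}
\qquad\text{whenever }\tfrac12\eps\bar k_i\le\log M\le\eps\bar k_i .
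\]
\end{proposition}

\subsection{The linearized equation}

Let $f_t(x)=2t^{-2}e^{-2x/t}$ be the density of the flow in Lemma~\ref{rigid}. The linearization
of \eqref{flow} around it is
\begin{equation}\label{lin}
\partial_tu=\partial_ru+2w,\qquad w_t(r)=\int_0^\infty f_t(x)\,u_t((r-x)_+)\,dx,\qquad r\ge0,\ t\ge1 .
\end{equation}
We solve it in integrated form, in the space of continuous functions with norm
$\|u\|=\sup_ze^{\lambda z}|u(z)|$. Put $(\cL_tu_1)(z)=t\,u_t(tz)$. Scale invariance gives
$\cL_t\cL_{t'}=\cL_{tt'}$.

Apply Gronwall's inequality on $[1,t]$ with the fixed weight $e^{\lambda r/t}$. This gives
$\|\cL_t\|\le t^5$. If $u$ vanishes on $[0,z_0]$, it also gives
\begin{equation}\label{far}
\|\cL_tu\|\le t^5e^{-\lambda z_0(1-1/t)}\|u\| .
\end{equation}
Substitution in \eqref{lin} shows that
\[
e_1(z)=(1+z)e^{-2z},\qquad e_2(z)=(1-2z)e^{-2z}
\]
satisfy $\cL_te_1=t^2e_1$ and $\cL_te_2=t^{-1}e_2$. The first mode leads away from criticality.
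The second is the shift of time, that is, a change of the unit of length. Let $E$ be their span.

\begin{lemma}\label{huy}
For every large $A$ there is a linear map $\Pi$ into $E$ such that $\Pi u$ depends only on the
restriction of $u$ to $[0,A]$, $\|\Pi\|\le A^C$, and
\[
\|\cL_t-\cL_t\Pi\|+\|(\Pi-{\rm id})|_E\|\le A^Ce^{-\lambda A/2},\qquad A-1\le t\le A+1 .
\]
\end{lemma}

\begin{proof}
We have $(\partial_r+\frac2t)w=\frac2{t^2}u$. Hence, in the sense of distributions,
\[
(\partial_t-\partial_r)(\partial_r+\tfrac2t)^2u
=2(\partial_r+\tfrac2t)^2w-\tfrac4{t^2}(\partial_r+\tfrac2t)u=0 .
\]
So $(\partial_r+\frac2t)^2u$ is transported to the left at unit speed. If $u_1$ is supported in
$[0,A-2]$, then $(\partial_r+\frac2t)^2u_t=0$ on $(0,\infty)$ for $t\ge A-1$. This means that
$\cL_tu_1\in E$.

Let $\chi$ be a continuous cutoff that equals $1$ on $[0,A-3]$ and $0$ on $[A-2,\infty)$. Define
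$\Pi u=(\cL_{A-1}|_E)^{-1}\cL_{A-1}(\chi u)$. Then $\cL_t\Pi u=\cL_t(\chi u)$ for $t\ge A-1$. Both
estimates follow from \eqref{far}, applied to $(1-\chi)u$.
\end{proof}

\subsection{Proof of Proposition~\ref{match}}

We choose, in this order, a large $A$, a small $\eps$ with $(1+\eps)^R=A$ for an integer $R$, and
a large length $n_0$. Put $n_{i+1}=\lfloor n_i^\eps\rfloor n_i$ and $k_i=\log n_i$. Let $\tilde n_0$
be an integer between
\[
\tilde n_0^-=\lceil n_0e^{-\eps^2k_0}\rceil\qquad\text{and}\qquad\tilde n_0^+=\lfloor n_0e^{\eps^2k_0}\rfloor,
\]
and put $\tilde n_i=\tilde n_0n_i/n_0$. By Proposition~\ref{profile}, the systems $(\theta,n_i)$ and
$(\tilde\theta,\tilde n_i)$ are $k_i$-regular. Let $\cD_i,u_i$ belong to this pair, and put
\[
\Delta_i=\|\cD_i\|_{k_i}\le C,\qquad\hat u_i(z)=k_iu_i(k_iz).
\]

\step1 \emph{One step.} We claim that
\begin{equation}\label{lstep}
\|\hat u_{i+1}-\cL_{k_{i+1}/k_i}\hat u_i\|\le C\eps^2\Delta_i,\qquad
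\Delta_{i+1}\le C\|\hat u_i\|+C\eps\Delta_i+k_{i+1}^{-J}.
\end{equation}
The second bound is Proposition~\ref{step}(i). For the first, rescale \eqref{onestep} by $k_i$.
Multiplied by $e^{\lambda r}$, its inner integral is a function of $x$ that vanishes at $0$. This
function and its derivative are bounded by $Ce^{\lambda x}\|\hat u_i\|$, uniformly in $r$. By
Proposition~\ref{profile}, we may therefore replace $f+\tilde f$ by $2f_1(x)\,dx$, at a cost
$C\eps^2\|\hat u_i\|$.

On the other hand, the solution of \eqref{lin} satisfies
$u_{1+\sigma}=u_1(\cdot+\sigma)+O(\eps\|u_1\|)$ for $\sigma\le\eps$. Also
$f_{1+\sigma}(x-\sigma)=f_1(x)+O(\eps)$ in $L^1(e^{\lambda x}dx)$ on $\{x>\sigma\}$. Inserting both
into the integrated form of \eqref{lin} gives the same expression, up to $O(\eps^2\|u_1\|)$. This
proves \eqref{lstep}.

\step2 \emph{One cycle of $R$ steps.} Put
\[
D_j=\Delta_{jR},\qquad A_j=k_{(j+1)R}/k_{jR}=A+o(1),\qquad\Pi\hat u_{jR}=\sa_je_1+\sfb_je_2 .
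\]
By \eqref{lstep}, the quantity $\|\hat u_i\|+\eps\Delta_i$ grows in one step by at most a factor
$1+C\eps$ and a term $\eps k_{i+1}^{-J}$. So $\Delta_i\le A^CD_j$ throughout the cycle that starts at
$jR$. Summing the errors in \eqref{lstep}, we get for $i$ in this cycle
\[
\|\hat u_i-\cL_{k_i/k_{jR}}\hat u_{jR}\|\le A^C\eps D_j .
\]
Combine this with Lemma~\ref{huy}, and use the second bound in \eqref{lstep} for the last step of
the cycle. There is a $C_4\ge1$, independent of $J$, $A$ and $\eps$, such that
\begin{align}
|\sa_{j+1}-A_j^2\sa_j|+|\sfb_{j+1}-A_j^{-1}\sfb_j|&\le\varpi D_j,\label{c1}\\
D_{j+1}&\le A^{C_4}(|\sa_j|+|\sfb_j|)+(\varpi+2A^{-J})D_j,\label{c2}
\end{align}
where $\varpi=A^{C_4}(\eps+e^{-\lambda A/2})$. Put $\vartheta=A^{-C_4-J}$. Choose $A$ and $\eps$ such
that $\varpi\le\vartheta/10A$.

\step3 \emph{An invariant cone.} Call $j$ \emph{slow} if $|\sa_j|+|\sfb_j|\ge\vartheta D_j$. If $j$
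is not slow, then \eqref{c2} gives
\begin{equation}\label{fast}
D_{j+1}\le4A^{-J}D_j\le A_j^{-(J-1)}D_j .
\end{equation}
If $j$ is slow, then \eqref{c1} and \eqref{c2} give
\[
|\sa_{j+1}|+|\sfb_{j+1}|\ge(|\sa_j|+|\sfb_j|)/2A,\qquad D_{j+1}\le4A^{C_4}(|\sa_j|+|\sfb_j|).
\]
Hence $j+1$ is slow as well.

Suppose that $j$ is slow and that $|\sa_j|\ge|\sfb_j|$. By \eqref{c1}, this inequality persists and
$|\sa_j|$ at least doubles in every later cycle. That is impossible, because $D_j$ is bounded.
(This is where we use that both systems are critical.) Hence every slow $j$ satisfies
\begin{equation}\label{slow}
|\sfb_j|\ge\vartheta D_j/2 .
\end{equation}
By \eqref{c1}, $\sfb_{j+1}$ then has the same sign as $\sfb_j$.

\step4 \emph{Choice of the unit of length.} Take $\tilde n_0=\tilde n_0^\pm$. By
Proposition~\ref{profile}, for $i\le R$ we have, in norm,
\[
\hat u_i=\pm\eps^2(k_0/k_i)\,e_2+O(\eps^4).
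\]
Iterating the second bound in \eqref{lstep} gives $D_1\le C\eps^2$, while Lemma~\ref{huy} gives
$\pm\sfb_1\ge\eps^2/2A$. So $j=1$ is slow. By Step 3, $\pm\sfb_j>0$ for all $j\ge1$.

Let $j^*$ be the first $j$ with $k_{jR}\ge k_0^2$. Put $N=n_{j^*R}$ and $\bar k=\log N$; these do not
depend on $\theta$. As $\tilde n_0$ runs from $\tilde n_0^-$ to $\tilde n_0^+$, the number
$\sfb_{j^*}$ changes sign. By Lemma~\ref{poly}(i), it changes by at most
$C_J\bar k^{C_3+1}n_0^{-1/2}$ when $\tilde n_0$ increases by $1$. So we can choose $\tilde n_0$ such
that
\[
|\sfb_{j^*}|\le C_J\bar k^{C_3+1}e^{-k_0/2}.
\]
If $j^*$ is slow, then \eqref{slow} shows that $D_{j^*}$ is smaller than any power of $\bar k$.
Otherwise no $j\le j^*$ is slow, and \eqref{fast} gives $D_{j^*}\le C(k_0/\bar k)^{J-1}$. In both
cases
\[
D_{j^*}\le C_J\bar k^{-(J-1)/2}.
\]
Put $\tilde N=\tilde n_{j^*R}$, and apply Proposition~\ref{step}(i) once more, with an arbitrary
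$M$ in the stated range. Taking $n_0=\lceil\exp(2^i)\rceil$ yields the lengths $N_i$.\qed

\section{Proof of Theorem~\ref{main} and of the corollaries}\label{S6}

\subsection{Proof of Theorem~\ref{main}}

Fix a large $J$. Take a small $\eps$ and a length $N=N_i$ from Proposition~\ref{match}, and write
$\bar k=\log N$. Multiplicative constants may now depend on $J$. The exponents $C_3$, $C_5$ and
$C_6$ do not.

\step1 \emph{Two observables.} Let $\chi_1(z)=e^{2z}1_{[0,1]}(z)$ and $\chi_2=1_{[0,1/2]}$. Then
\[
0\le\chi_2\le\chi_1,\qquad\int\chi_1e_2=0,\qquad\int\chi_2e_2=1/2e .
\]
Let $\varphi$ be a smooth probability density supported in $(\eps/2,\eps)$. For $l=1,2$ and
$|c|\le\eps$ define
\begin{align*}
\Phi_l(\theta)&=\sum_{M\in\N}\frac{\varphi(\bar k^{-1}\log M)}{M\bar k}\int\chi_l(r/\bar k)\,F^\theta_{MN}(r)\,dr,\\
\Gamma_l(c)&=\int dt\,\varphi(t-c)\int\chi_l(r/\bar k)\,F^{\tilde\theta}_{\lfloor N^{1+t}\rfloor}(r)\,dr .
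\end{align*}
Apply Proposition~\ref{match}, and use Lemma~\ref{poly}(i) to replace the sum by an integral. For
each $\theta\in\cK$ we find a $c$, with $|c|\le\bar k^{-1/2}$, such that
\begin{equation}\label{oncurve}
\Phi_l(\theta)=\Gamma_l(c)+O(\bar k^{1-J/2}),\qquad l=1,2 .
\end{equation}
The derivatives of $\Gamma_l$ fall on $\varphi$, so they are bounded uniformly in $i$.
Proposition~\ref{profile} and an integration by parts give
\[
\Gamma_l'(c)=-\int\chi_le_2+O(\eps)+o(1),
\]
where the $O(\eps)$ has an absolute constant. Hence, for small $\eps$ and large $i$, the function
$\Gamma=\Gamma_1\circ\Gamma_2^{-1}$ is well defined, its derivatives are bounded uniformly in $i$,
and $|\Gamma'|\le\frac12$.

\step2 \emph{An approximate equation for the critical set.} Put
\[
\Upsilon(\theta)=\Phi_1(\theta)-\Gamma(\Phi_2(\theta)).
\]
By \eqref{oncurve}, $\Upsilon=O(\bar k^{1-J/2})$ on $\cK$. By Lemma~\ref{poly}(ii), there is a $C_5$
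such that $\Upsilon$ is defined within distance $\bar k^{-C_5}$ of $\cK$, and its derivatives of
order $j$ are $O(\bar k^{C_5j})$ there.

Every term of $X_n$ contains at least one factor $e^a$. Therefore
\[
\partial_aF_n(r)\ge\E[X_n\psi_r'(X_n)]\ge c\,f_n((r,\infty)).
\]
Hence $0\le\partial_a\Phi_2\le\partial_a\Phi_1$. By Proposition~\ref{profile},
$\partial_a\Phi_1\ge c$ on $\cK$. So $\partial_a\Upsilon\ge c/2$ on $\cK$, and
$\partial_a\Upsilon\ge c/4$ within distance $\bar k^{-3C_5}$ of $\cK$.

\step3 \emph{Approximation by smooth functions.} Suppose that $J/2-1>3C_5$. For each
$\p\in\mathcal P$, the equation $\Upsilon(\p,a)=0$ has exactly one solution $a=a_i(\p)$ with
$|a-a_c(\p)|\le\bar k^{-3C_5}$. Since $a_c$ is continuous, the implicit function theorem shows that
$a_i$ is smooth. It also gives a $C_6$ such that, for all $m\geq1$,
\[
\|a_i-a_c\|_{C^0(\mathcal P)}=O(\bar k_i^{1-J/2}),\qquad\|a_i\|_{C^m(\mathcal P)}=O(\bar k_i^{C_6m}).
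\]
Recall that $\bar k_i\asymp4^i$. The interpolation inequality
$\|\cdot\|_{C^m}^2\le C\|\cdot\|_{C^0}\|\cdot\|_{C^{2m}}$ yields
\[
\|a_{i+1}-a_i\|_{C^m(\mathcal P)}=O\big(4^{\,i(1/2-J/4+C_6m)}\big).
\]
This is summable when $J>4C_6m+2$, so $a_c\in C^m(\mathcal P)$. Since $J$ and the ball
$\mathcal P$ are arbitrary, the theorem follows.\qed

\subsection{Proof of Corollaries~\ref{cop}--\ref{ratio}}

By (F3), the critical curve of the copolymer lies in $\cU$ and is the zero set of $S=-a_c$. The
function $S(\beta,\cdot)$ is convex, and it is strictly negative to the right of its zero. Hence
$\partial_hS<0$ on the curve. Corollary~\ref{cop} follows from Theorem~\ref{main} and the implicit
function theorem.

For the pinning model with $\frac32\le\alpha<2$, the quenched and annealed critical points differ
for every $\beta>0$ \cite{DGLT09,GLT11}. So $\cU=(0,\infty)$, which gives Corollary~\ref{pin}.

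Finally, fix $\beta$ and regard $g$ as a convex function of $(h,a)$. Let $h<h_c^{\rm que}(\beta)$.
Any limit point $w=(w_h,w_a)$ of the gradients of $\frac1n\E\log Z(0,n)$ at $(h,0)$ is a
subgradient of $g$. The corresponding limit of $R_n$ is $-w_h/(2\beta w_a)$. The subgradient
inequality gives
\[
w\cdot(h'-h,\,a')\le-g(\beta,h,0)<0\qquad\text{whenever }a'\le a_c(\beta,h').
\]
In particular $w_a>0$. As $h\uparrow h_c^{\rm que}(\beta)$, every limit point of $w/|w|$ is thus an
outward normal of the convex set $\{a'\le-S(\beta,h')\}$ at $(h_c^{\rm que}(\beta),0)$. By
Theorem~\ref{main} this normal is unique, and it is proportional to $(\partial_hS,1)$. This proves
Corollary~\ref{ratio}.\qed

\end{document}
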